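\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\vpi}{\varpi}
\newcommand{\vphi}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\Zl}{{\mathbb Z}_\ell}
\newcommand{\Fl}{{\mathbb F}_\ell}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\Flb}{\overline{\mathbb F}_\ell}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\BdR}{B_{\rm dR}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Hom}{{\rm Hom}}
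\newcommand{\Mat}{{\rm Mat}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Act}{{\rm Act}}
\newcommand{\Spa}{{\rm Spa}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\cInd}{\mbox{c-Ind}}
\newcommand{\tM}{\widetilde M}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sub}{\subset}

\begin{document}

\begin{center}\Large
{\bf Moduli spaces of local shtukas and their supercuspidal cohomology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small {\bf Abstract.} Let $G$ be a connected reductive group over a
non-Archimedean local field $F$. We show that the compactly supported
intersection cohomology of every moduli space of local $G$-shtukas vanishes
below the middle degree. It follows that a representation with supercuspidal
Fargues-Scholze parameter occurs only in the middle degree, and that the
Hecke operators on $\Bun_G$ are exact on such representations, both in
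characteristic zero and modulo $\ell$. No condition is imposed on $G$, on $F$,
on the cocharacter or on the prime $\ell \neq p$, and no global moduli space is
used. The proof rests on a covering of the infinite level space by a Zariski
closed subspace of a perfectoid polydisc, and on a Morse theoretic argument
which shows that a relative form of Artin vanishing is a local property.}

\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field of residue characteristic $p$, and let
$\pi$ be an irreducible supercuspidal representation of $GL_n(F)$. The main
theorem of Strauch's paper \cite{St} describes the spaces $\Hom(H^i_c,\pi)$,
where $H^i_c$ is the cohomology of the Lubin-Tate tower. Their alternating sum
is, up to sign, $n$ times the Jacquet-Langlands transfer of $\pi$, and under a
finiteness hypothesis (H) on the boundary only the middle degree contributes.
The Lubin-Tate tower is the first example of the towers of local shtukas, which
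are attached to a reductive group $G$ over $F$, an element $b$ of the Kottwitz
set and a cocharacter $\mu$, cf. \cite{SW2}. In this paper we prove the
concentration in the middle degree for all of these towers, and for all
representations of $G(F)$ whose Fargues-Scholze parameter is supercuspidal. The
coefficients may be $\Qlb$ or $\Flb$, and there is no auxiliary hypothesis. The
precise statement is Theorem \ref{main}.\\

{\it Historical overview.} The supercuspidal cohomology of the Lubin-Tate tower
was determined with global methods by Boyer \cite{Bo} and by Harris and Taylor
\cite{HT}. Mieda \cite{Mi} gave a local proof of the concentration in the middle
degree which does not need (H), and Dat \cite{Da} treated integral and torsion
coefficients. After Fargues and Scholze \cite{FS} had attached a semisimple
parameter to every irreducible representation, Hansen, Kaletha and Weinstein
\cite{HKW} extended Strauch's computation of the Euler-Poincar\'e characteristic
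to all $G$ and $\mu$ over $p$-adic fields.

The individual degrees have remained less accessible. The closest earlier result
is Hansen's \cite[Thm. 1.1]{Ha1}. It gives the concentration in the middle degree
for supercuspidal parameters over $\Qlb$ when $F$ is $p$-adic, $\mu$ is
minuscule, and the tower uniformizes the basic locus of a global Shimura variety.
Results for other cocharacters have been obtained for $GL_n$ (\cite{AL},
\cite{Zo}) and for several classical groups (\cite{Ham}, \cite{BMHN}, \cite{Pe},
\cite{ShW}), where global input is again needed. Castro \cite{Cas} derives the
exactness of Hecke operators at generic parameters from forms of the categorical
Langlands conjecture which include its behaviour at supercuspidal parameters.
For a group of type $G_2$, $F_4$ or $E_8$ there is no Shimura variety to start
from.

Hansen explained in \cite[\S 1.3]{Ha1} that vanishing below the middle degree,
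combined with duality, would remove his global hypothesis. For minuscule $\mu$
this vanishing would follow from the conjecture of Hansen and Scholze that local
Shimura varieties are Stein. That conjecture is known only in special cases, most
recently for $GL_n$ with $n$ odd and $\mu = (1,1,0,\ldots,0)$, by Yang \cite{Ya}.
For general $\mu$ the moduli spaces are not rigid spaces at all.\\

{\it The present approach.} We follow the route indicated by Hansen, but we prove
the vanishing without showing that anything is Stein at finite level. A point of
the infinite level space is a matrix of sections of a line bundle on the
Fargues-Fontaine curve; for Rapoport-Zink spaces this description is due to
Scholze and Weinstein \cite{SW1}. After passing to a torsor under an $F$-vector
space, which loses no $\ell$-adic information, the infinite level space becomes
Zariski closed in a perfectoid polydisc. The dimension of this polydisc is far
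too large, and functions on it need not come from finite level, so the known
forms of Artin vanishing do not give the right bound.

The new step is to show that a relative form of Artin vanishing is a local
property of an affinoid perfectoid space. We take a minimal convex set on which a
given cohomology class survives, and cut a small cap off it. This is modelled on
the Morse theory of Andreotti and Frankel \cite{AF} and the bumping method of
Andreotti and Grauert \cite{AG}, and the caps are found by a peak point argument
as in the theory of uniform algebras. A small cap lies over a single Schubert
cell, and there the question reduces to smooth affinoids of the correct dimension.

We do not prove the Stein conjecture. Nor do we prove the full conjecture of
Kottwitz. Assuming the refined local Langlands correspondence, we obtain the
formula of \cite{HKW} as an isomorphism of representations (Cor.
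\ref{kottwitz}). For quasi-split semisimple groups and compatible parameters we
also obtain the action of the Weil group (Cor. \ref{weil}), but with a labelling
of the $L$-packet which we do not identify with the endoscopic one.\\

{\it Summary of content.} In the second section we introduce the spaces, list
what we use from \cite{FS}, and state the main theorem. The third section
contains the Morse theory and does not mention shtukas. In section four we
construct the covering and prove the vanishing below the middle degree. Section
five deduces the statements about supercuspidal parameters. The appendix treats
Weierstrass domains in smooth affinoids.\\

{\bf Notation.} $F$ has arbitrary characteristic, $\vpi$ is a uniformizer, $k$ is
an algebraic closure of the residue field, and $\ell \neq p$ is a prime. $C^\sharp$
is the completion of an algebraic closure of $F$. Its tilt $C$ is the completion
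of an algebraic closure of $k((t))$. All perfectoid spaces and v-sheaves are over
$C$, and $\bbD$ is the perfectoid open unit disc. Radii of closed polydiscs lie
in $|C^\times|$. We use the \'etale cohomology of \cite{Sch2}. $G$ is a connected
reductive group over $F$ with dual group $\hat G$, and $K$ always denotes an open
pro-$p$ subgroup of $G(F)$. Representations of $G(F)$ are smooth.

\section{Moduli spaces of local shtukas}

\subsection{The spaces and their cohomology}

\begin{para}
For an affinoid perfectoid space $S$ let $X_S$ be the Fargues-Fontaine curve of
$F$, and let $\infty$ be the divisor defined by $C^\sharp$. We write $B_e(S)$ for
the ring of functions on $X_S - \infty$ which are meromorphic along $\infty$, and
$\BdR^+(S)$ for the completion along $\infty$. Let $\xi$ be a uniformizer of
$\BdR^+(C)$. The ring $B_e(S)$ is a principal ideal domain if $S$ is a geometric
point \cite{FF}.

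Fix a maximal torus and a Borel subgroup of $G$ over the separable closure of $F$,
which is contained in $\BdR^+(C)$. Let $\Gr = LG/L^+G$ be the
$\BdR^+$-Grassmannian. For a dominant cocharacter $\lambda$ the Schubert cell
$\Gr_\lambda$ is the $L^+G$-orbit of $\xi^\lambda$. Its dimension is
$d_\lambda = \sum_{a > 0} \langle a,\lambda \rangle$, and its closure is
$\Gr_{\le \lambda}$. Let $\Sigma$ be a finite set of dominant cocharacters which
contains, with $\lambda$, all dominant $\lambda' \le \lambda$. The union
$\Gr_\Sigma$ of the corresponding cells is a proper spatial diamond, cf.
\cite[VI.2]{FS}.
\end{para}

\begin{para}\label{spaces}
Fix $b \in B(G)$. Let $\cE_b$ be the associated $G$-torsor on $X_C$, and trivialize
it over $\BdR^+(C)$. A section $s$ of $\cE_b$ over $\Spec B_e(S)$ gives an element
$g_s \in G(\BdR(S))$, hence a point of $\Gr$. We let $M_\infty(S)$ be the set of
those $s$ for which this point lies in $\Gr_\Sigma$. The period map
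$$M_\infty \lra \Gr_\Sigma$$
is a $G(F)$-torsor over an open subspace, namely the locus where the modification
of $\cE_b$ is trivial (\cite[III.2.4]{FS}, \cite[Lecture 23]{SW2}). This subspace
is partially proper, i.e. stable under specialization. The quotient
$M_K = M_\infty/K$ is separated and \'etale over $\Gr_\Sigma$, and $G_b(F)$ acts on
it. For $\Sigma = \{\lambda \le \mu\}$ these are the moduli spaces of local
shtukas, and for minuscule $\mu$ and $p$-adic $F$ they are the local Shimura
varieties.
\end{para}

\begin{para}
Let $\Lambda$ be $\Zl$, $\Qlb$ or $\Flb$, and let $V$ be a representation of
$\hat G$ on a finite free $\Lambda$-module. The geometric Satake equivalence
\cite[VI]{FS} attaches to $V$ an $L^+G$-equivariant perverse sheaf $\cS_V$, and we
choose $\Sigma$ so that $\Gr_\Sigma$ contains its support. We use the same symbol
for its pull-backs. As in \cite[IX.3]{FS} and \cite{HKW} we put
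$$H^i_c(M_K) = \varinjlim_Y H^i_c(Y,\cS_V) \,, \qquad
H^i_c = \varinjlim_K H^i_c(M_K) \,,$$
where $Y$ runs over the quasi-compact open subspaces of $M_K$. For $\Lambda = \Zl$
the complex $R\Gamma_c(Y,\cS_V)$ is the derived limit of its versions modulo
$\ell^r$. For $\Lambda = \Qlb$ one chooses a $\Zl$-form of $V$ and extends scalars.

With this normalization {\it the middle degree is zero}. If $V$ has minuscule
highest weight $\mu$, then $\cS_V = \Lambda[d_\mu]$, and our $H^i_c$ is the usual
cohomology in degree $d_\mu + i$.
\end{para}

\subsection{Hecke operators and parameters}

\begin{para}\label{facts}
Let $\Lambda$ be $\Qlb$ or $\Flb$, with a fixed square root of $p$. Write
$D(\Bun_G)$ for the category $D_{\rm lis}(\Bun_G,\Lambda)$ of \cite{FS}. It has a
semi-orthogonal decomposition into the derived categories of representations of
the groups $G_b(F)$, and we denote by $i_b$ the inclusion of the stratum of $b$.
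The basic strata are open. We will use the following results of Fargues and
Scholze.

(F1) The Hecke operator $T_V$ on $D(\Bun_G)$ has $T_{V^\vee}$ as left and right
adjoint. It preserves the objects whose restrictions to all strata are admissible.
For $\Lambda = \Flb$ it is given by the kernel $\cS_V$ on the Hecke correspondence,
and so lowers cohomological degrees by a bounded amount. Cf. \cite[IX.2]{FS}.

(F2) The complex $i_b^* T_V i_{1!} \, \cInd_K^{G(F)} \Lambda$ is compact, and its
cohomology groups are the $H^i_c(M_K)$, compatibly with the action of $G(F)$ on the
tower. For basic $b_0$ there is an isomorphism $\Bun_G \simeq \Bun_{G_{b_0}}$ which
takes $b_0$ to $1$ and is compatible with the Hecke operators. Cf.
\cite[IX.3, III.4.3, IX.7]{FS}. (Other normalizations change $V$ by an involution.
This does not matter, since we treat all $V$.)

(F3) The excursion operators are endomorphisms of the identity functor of
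$D(\Bun_G)$ which commute with all $T_V$. They act on representations of $G_b(F)$
through the Bernstein centre. The scalars by which they act on an irreducible
representation $\sigma$ determine, and are determined by, a semisimple parameter
$W_F \ra {}^LG(\Lambda)$, the {\it parameter of $\sigma$}. It factors through a
proper Levi subgroup if $b$ is not basic, and also if $\sigma$ is a subquotient of
the parabolic induction of an irreducible representation of a proper Levi
subgroup. For basic $b$ it is the Fargues-Scholze parameter of $\sigma$, and
passing to the contragredient changes it by the Chevalley involution. Cf.
\cite[IX.4, IX.5, IX.7]{FS}.

A semisimple parameter $\vphi$ is {\it supercuspidal} if it does not factor through
a proper parabolic subgroup. A representation is {\it of type $\vphi$} if all its
irreducible subquotients have parameter $\vphi$.
\end{para}

\subsection{Statement of the main result}

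\begin{thm}\label{main}
Let $F$, $G$, $b$, $V$ and $\ell \neq p$ be arbitrary.

(i) For $\Lambda = \Zl$, $\Qlb$ or $\Flb$ one has $H^i_c(M_K) = 0$ for all $i < 0$.
For $\Lambda = \Zl$ the group $H^0_c(M_K)$ is torsion-free.

(ii) Let $\Lambda$ be $\Qlb$ or $\Flb$, let $\vphi$ be a supercuspidal parameter,
and let $b_0$ be basic. Let $\pi$ be a representation of $G_{b_0}(F)$ of finite
length and of type $\vphi$. Then the complex $i_b^* T_V i_{b_0!} \pi$ is zero if $b$
is not basic. If $b$ is basic, it is concentrated in degree zero, and is a
representation of finite length and of type $\vphi$.

(iii) Let $\Lambda$ be $\Qlb$ or $\Flb$, and let $\pi$ be an irreducible
representation of $G(F)$ with supercuspidal parameter $\vphi$. If $i \neq 0$, or if
$b$ is not basic, then
$$\Hom_{G(F)}(H^i_c,\pi) = 0 \,,$$
and $\pi$ is not even a subquotient of the largest quotient of $H^i_c$ having the
central character of $\pi$. If $b$ is basic, the smooth vectors in
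$\Hom_{G(F)}(H^0_c,\pi)$ form the contragredient of $i_b^* T_V i_{1!} \pi^\vee$. This
is a representation of $G_b(F)$ of finite length and of type $\vphi$.
\end{thm}

{\it Remark.} Supercuspidal $\Qlb$-representations of $GL_n(F)$ have supercuspidal
parameters \cite[IX.7.4]{FS}, so (iii) contains the vanishing assertion of the main
theorem of \cite{St}. Part (ii) gives the exactness which is predicted in
\cite[X.2]{FS}. In general it is not enough to assume that $\pi$ itself is
supercuspidal. If $G(F)$ is the multiplicative group of a division algebra of
degree $n$, the trivial representation is supercuspidal, and it occurs in the
Drinfeld tower in $n$ different degrees \cite{SS}.

\section{Morse theory on affinoid perfectoid spaces}

In this section all cohomology has coefficients in $\Fl$.

\subsection{Convex sets and the index}

\begin{para}\label{setup}
Let $U = \Spa(R,R^+)$ be affinoid perfectoid. The set $[U]$ of points of rank one
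is compact Hausdorff for the weakest topology in which all functions $|f|$,
$f \in R$, are continuous. The map $\nu: U \ra [U]$, which sends a point to its
generalization of rank one, is continuous and closed, and $\nu^{-1}(x)$ is the
closure of $x$. By a {\it neighbourhood} of $x \in [U]$ we mean an open subset of
$U$ containing $\nu^{-1}(x)$. It contains a rational neighbourhood, and it contains
$\nu^{-1}(O)$ for some open $O \sub [U]$ with $x \in O$.

For a locally closed $A \sub [U]$ let $H^i_!(A)$ be the cohomology of $U$ with
coefficients in the constant sheaf on $\nu^{-1}(A)$, extended by zero. These groups
have the following properties.

(a) For closed $A' \sub A$ the sequence $H^i_!(A - A') \ra H^i_!(A) \ra H^i_!(A')$
is exact.

(b) For a decreasing filtered family of closed subsets $A_j$ of $A$ one has
$H^i_!(\bigcap A_j) = \varinjlim H^i_!(A_j)$. Indeed, the corresponding statement
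holds for the sheaves, and cohomology on $U$ commutes with filtered colimits.

(c) If $\nu^{-1}(\overline A)$ lies in an open affinoid $W \sub U$, then $H^i_!(A)$
can be computed on $W$.

A subset of $[U]$ is {\it convex} if it is an intersection of sets
$\{|f| \le 1\}$ with $f \in R$. The vanishing locus of an ideal is convex, because
an ideal is stable under multiplication by $C$. We say that $U$ has
{\it index $\le d$} if
$$H^i_!(Z \cap \{|f| > 1\}) = 0$$
for all $i > d$, all convex $Z \sub [U]$ and all $f \in R$.
\end{para}

\begin{prop}\label{morse}
Let $Z' \sub Z \sub [U]$ be convex. Suppose that every point of $Z - Z'$ has an
affinoid neighbourhood of index $\le d$. Then $H^i_!(Z - Z') = 0$ for $i > d$. In
particular, $U$ has index $\le d$ if every point of $[U]$ has an affinoid
neighbourhood of index $\le d$.
\end{prop}

{\it Proof.} Suppose that $\alpha \in H^i_!(Z - Z')$ is non-zero, with $i > d$. By
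(b) and Zorn's lemma there is a minimal convex set $Z_1$, $Z' \sub Z_1 \sub Z$, such
that $\alpha$ has non-zero image in $H^i_!(Z_1 - Z')$. Clearly $Z_1 \neq Z'$. By a
{\it cap} we mean a non-empty set of the form
$$D_f = Z_1 \cap \{|f| > 1\} \,,$$
where $f \in R$ satisfies $|f| \le 1$ on $Z'$. Caps exist because $Z'$ is convex. We
claim the following.

($\ast$) Given a cap $D_f$, an element $g \in R$ and $\vep > 0$, there is a cap
$D_{f'}$ with closure in $D_f$ on which $|g|$ varies by at most $\vep$.

Let $m > 1$ be the maximum of $|f|$ on $Z_1$, and let $a$ be the maximum of $|g|$ on
$Z_1 \cap \{|f| = m\}$. By compactness there is $m' \in |C^\times|$ with
$1 < m' < m$ such that $|g| < a + \vep/2$ on $Z_1 \cap \{|f| \ge m'\}$. If $a = 0$ we
take $f' = f/c$ with $|c| = m'$. If $a > 0$ we may assume $\vep < a$, and we take
$$f' = f^r g/c \,, \qquad c \in C \,, \quad m^r(a - \vep/2) \le |c| < m^r a \,.$$
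For large $r$ one has $|f'| \le 1$ on $Z_1 \cap \{|f| \le m'\}$, and this set contains
$Z'$. The set $D_{f'}$ contains the points where $|f| = m$ and $|g| = a$. On $D_{f'}$
we have $|f| > m'$ and $|g| > |c|/m^r \ge a - \vep/2$. This proves ($\ast$).

By ($\ast$) there is a cap $D_f$ whose closure is disjoint from $Z'$. Cover this
closure by finitely many open sets $O_j \sub [U]$ such that $\nu^{-1}(O_j)$ lies in
an open affinoid of index $\le d$. By compactness there are $g_1,\ldots,g_s \in R$
and $\vep > 0$ such that any subset of $\overline{D_f}$ on which each of
$|g_1|,\ldots,|g_s|$ varies by at most $\vep$ lies in one of the $O_j$. Applying
($\ast$) $s$ times, we find a cap $D_{f'}$ whose closure lies in one of the $O_j$. By
(c) we have $H^i_!(D_{f'}) = 0$. The set $Z_2 = Z_1 - D_{f'}$ is convex and contains
$Z'$, and by (a) the image of $\alpha$ in $H^i_!(Z_2 - Z')$ is non-zero. This
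contradicts the minimality of $Z_1$.

The last assertion is the case $Z' = Z \cap \{|f| \le 1\}$. \hfill $\Box$

\subsection{Standard morphisms}

\begin{para}
A morphism of affinoid perfectoid spaces is a {\it tower} if it is a finite
composition of rational embeddings and torsors under profinite groups. A morphism
$Y' \ra Y$ of v-sheaves is {\it standard} if the following holds for every affinoid
perfectoid $S \ra Y$: the fibre product $Y' \times_Y S$ is a perfectoid space, and
the closure of each of its points of rank one lies in an open affinoid which is a
tower over $S$. Examples are towers, immersions which are open and closed, and the
inclusion of a closed polydisc in $\bbD^d$.

We say that $Y$ has {\it property $(I_d)$} if every affinoid perfectoid space with a
standard morphism to $Y$ has index $\le d$.
\end{para}

\begin{lemma}\label{standard}
(i) Standard morphisms are stable under base change and composition. Partially
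proper open immersions and torsors under locally profinite groups are standard.

(ii) Let $\Gamma$ be the union of an increasing sequence of compact open subgroups
$\Gamma_n$, and let $\cT$ be a $\Gamma$-torsor over a spatial diamond $Y$. Then, for
some $n$, an open and closed subspace of $\cT$ is a $\Gamma_n$-torsor over $Y$.
\end{lemma}

{\it Proof.} (i) Stability under base change is clear. Stability under composition
holds because towers can be composed, and because the closure of a point maps into
the closure of its image. A partially proper open subset of $S$ contains a rational
neighbourhood of each of its points of rank one.

Let $\cT \ra S$ be a torsor under a locally profinite group $\Gamma$. It is a
perfectoid space \cite[Lemma 10.13]{Sch2}. Over the completed residue field of
$x \in [S]$ it is given by a continuous homomorphism from the Galois group to
$\Gamma$, whose image lies in a compact open subgroup $H$. So the \'etale morphism
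$\cT/H \ra S$ has a section over $x$. This morphism is partially proper, hence the
section extends to $\nu^{-1}(x)$. As $\nu^{-1}(x)$ is the limit of the rational
neighbourhoods of $x$, the section extends to one of them. Over this neighbourhood
$\cT$ is a disjoint union of torsors under conjugates of $H$.

(ii) The \'etale morphism $\cT/\Gamma_1 \ra Y$ has a section over a spatial \'etale
covering $Y'$ of $Y$. Its two pull-backs to the quasi-compact space $Y' \times_Y Y'$
agree in $\cT/\Gamma_n$ for large $n$. So $\cT/\Gamma_n$ has a section over $Y$, and we
take its preimage. \hfill $\Box$

\begin{prop}\label{Id}
(i) $\bbD^d$ has property $(I_d)$.

(ii) If $Y$ is covered by partially proper open subspaces with property $(I_d)$, then
$Y$ has property $(I_d)$.

(iii) If $Y' \ra Y$ is a torsor under a finite-dimensional $F$-vector space and $Y'$
has property $(I_d)$, then so does $Y$.
\end{prop}

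{\it Proof.} (i) A standard morphism from an affinoid to $\bbD^d$ factors through a
closed polydisc $S$. By Prop. \ref{morse} it is therefore enough to show that a tower
$W$ over $S$ has index $\le d$. Let $Z \sub [W]$ be convex and $f \in \cO(W)$. The
pair
$$\bigl( \nu^{-1}(Z), \ \nu^{-1}(Z \cap \{|f| \le 1\}) \bigr)$$
is a filtered intersection of pairs $(P,P')$ of rational subsets. Here $P$ is given
by finitely many inequalities $|g| \le |c|$, and $P' \sub P$ is given by
$|f| \le |c|$, where $c \in C$ and $|c| > 1$. Cohomology takes such limits to
colimits \cite[Prop. 14.9]{Sch2}. So it suffices to show that the relative cohomology
$H^i(P,P')$ vanishes for $i > d$.

The space $S$ is a cofiltered limit of ordinary closed polydiscs of dimension $d$ over
finite extensions of $k((t))$. Rational subsets and finite \'etale coverings of such
a limit come from a finite stage, cf. \cite[\S 7]{Sch1}. Since $P$ is a tower over
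$S$, it is a cofiltered limit of smooth affinoids $P_j$ of dimension $d$ over finite
extensions of $k((t))$, and the rings $\cO(P_j)$ have dense joint image in $\cO(P)$.
Changing $f/c$ by a small element does not change $P'$. So we may assume that $f/c$
comes from some $P_j$, where it defines a Weierstrass domain $P'_j$. Every class in
$H^i(P,P')$ then comes from $H^i(P_{j,C},P'_{j,C})$ for some $j$. This group vanishes
for $i > d$ by Prop. \ref{runge}.

(ii) Let $U \ra Y$ be standard. Each point of $[U]$ has a rational neighbourhood which
maps to a member of the covering, by a standard morphism. Now apply Prop.
\ref{morse}.

(iii) Let $U \ra Y$ be standard. By Lemma \ref{standard} (ii), an open and closed
subspace $U'$ of $U \times_Y Y'$ is a torsor over $U$ under a lattice. It is affinoid
perfectoid and standard over $Y'$, so it has index $\le d$. It is also a limit of
finite \'etale coverings of $U$ of $p$-power degree. Hence pull-back to $U'$ is
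injective on the cohomology of any sheaf of $\Fl$-vector spaces on $U$. As preimages
of convex sets are convex, $U$ has index $\le d$. \hfill $\Box$

\subsection{Schubert cells}

For $m \ge 1$ let $\bbB_m(S) = H^0(X_S,\cO(m\infty))$, a subspace of $B_e(S)$. Recall
from \cite[II.2]{FS} that $\bbB_1 \simeq \bbD$, that $H^0(X_S,\cO) = \underline F(S)$,
and that $H^1(X_S,\cO)$ vanishes pro-\'etale locally on $S$. We give $\bbD$ the
$F$-linear structure of $\bbB_1$.

\begin{lemma}\label{euler}
There is an $F$-linear morphism $\bbD^m \ra \bbB_m$ which is a torsor under $F^{m-1}$.
Multiplication by $\xi^m$ induces a morphism $\bbB_m \ra \BdR^+/\xi^m$ which is a
torsor under $F$.
\end{lemma}

{\it Proof.} Two sections of $\cO(\infty)$ on $X_C$ without common zero define a
morphism to ${\mathbb P}^1_F$. We pull back the exact sequence
$0 \ra \cO(-1)^{m-1} \ra \cO^m \ra \cO(m-1) \ra 0$ and twist it, which gives
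$$0 \lra \cO^{m-1} \lra \cO(\infty)^m \lra \cO(m\infty) \lra 0 \,.$$
Taking sections proves the first assertion. For the second we use the inclusion
$\cO \sub \cO(m\infty)$ in the same way. \hfill $\Box$

\begin{prop}\label{cells}
The Schubert cell $\Gr_\lambda$ has property $(I_{d_\lambda})$.
\end{prop}

{\it Proof.} Let $N$ be the unipotent group generated by the root groups $U_a$ with
$\langle a,\lambda \rangle > 0$, and let $P_\lambda$ be the opposite parabolic
subgroup. Reduction modulo $\xi$ maps $\Gr_\lambda$ to the flag variety $G/P_\lambda$
over $C^\sharp$, cf. \cite[VI.2.4]{FS}. The group $L^+P_\lambda$ fixes $\xi^\lambda$,
so the preimage of the big cell is
$$Q = L^+N \cdot \xi^\lambda \simeq L^+N / \xi^\lambda L^+N \xi^{-\lambda} \,.$$
The translates of $Q$ under the Weyl group are partially proper open subspaces which
cover $\Gr_\lambda$. By Prop. \ref{Id} it is enough to find a morphism
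$\bbD^{d_\lambda} \ra Q$ which is a composition of torsors under finite-dimensional
$F$-vector spaces.

Number the roots $a_1,\ldots,a_s$ of $N$ so that $m_j = \langle a_j,\lambda \rangle$
is non-decreasing. Let $N_j$ be the quotient of $N$ by the root groups of index $> j$,
and put $Q_j = L^+N_j / \xi^\lambda L^+N_j \xi^{-\lambda}$. The root group of $a_j$ is
central in $N_j$, so $Q_j \ra Q_{j-1}$ is a torsor under $\BdR^+/\xi^{m_j}$. Let
$\sigma_j: \bbD^{m_j} \ra \BdR^+$ be the morphism of Lemma \ref{euler} followed by
multiplication by $\xi^{m_j}$, and define
$$\widetilde Q_j = \prod_{i \le j} \bbD^{m_i} \lra Q_j \,, \qquad
(y_i) \longmapsto \prod_{i \le j} u_{a_i}(\sigma_i(y_i)) \,,$$
where $u_a$ is a parametrization of $U_a$. The same formula lifts
$\widetilde Q_{j-1} \ra Q_{j-1}$ to $Q_j$. Therefore $\widetilde Q_j \ra Q_j$ factors
as
$$\widetilde Q_{j-1} \times \bbD^{m_j} \lra \widetilde Q_{j-1} \times \BdR^+/\xi^{m_j}
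\simeq \widetilde Q_{j-1} \times_{Q_{j-1}} Q_j \lra Q_j \,.$$
The first arrow is a composition of the required kind by Lemma \ref{euler}, and the
second is one by induction on $j$. Finally, $Q_s = Q$ and $\sum m_j = d_\lambda$.
\hfill $\Box$

\section{Vanishing below the middle degree}

\subsection{A covering of the infinite level space}

\begin{para}\label{zariski}
A subset of an affinoid perfectoid space is {\it Zariski closed} if it is the
vanishing locus of an ideal. Such a subset is again an affinoid perfectoid space, and
restriction of functions to it is surjective. Moreover, a subset is Zariski closed if
and only if it is so in a given untilt. These facts follow from a theorem of Bhatt and
Scholze, cf. \cite[Thm. 7.4, Rem. 7.5]{BS} and \cite[Thm. 5.8]{Sch2}. In particular,
being Zariski closed is transitive. It is also stable under finite unions and
arbitrary intersections.
\end{para}

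\begin{prop}\label{covering}
There are a finite-dimensional $F$-linear representation $E$ of $G(F)$, a
$G(F)$-equivariant $E$-torsor $\tM \ra M_\infty$, and an embedding $\tM \sub \bbD^e$,
for some $e$, with the following property. For $\lambda \in \Sigma$ let
$\tM_{\le \lambda}$ be the preimage of $\Gr_{\le \lambda}$. Then the intersections of
$\tM$ and of $\tM_{\le \lambda}$ with any closed polydisc in $\bbD^e$ are Zariski closed
subspaces of that polydisc.
\end{prop}

{\it Proof.} Choose a closed embedding $G \sub SL_n$, so that $G$ is closed in the
space $\Mat_n$ of matrices. The vector bundle associated to $\cE_b$ is free over the
principal ideal domain $B_e(C)$. After choosing a basis, the restriction of $\cE_b$ to
$\Spec B_e(C)$ becomes a closed subscheme of $\Mat_n$, on which $G(F)$ acts by right
multiplication. Since $\Sigma$ is finite, the points of $M_\infty$ have poles of
bounded order. Hence $M_\infty \sub \Mat_n(\bbB_m)$ for some $m \ge 1$. We let $\tM$ be
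the preimage of $M_\infty$ under
$$\bbD^{mn^2} = \Mat_n(\bbD^m) \lra \Mat_n(\bbB_m) \,.$$
By Lemma \ref{euler} this morphism is a torsor under $E = \Mat_n(F^{m-1})$, and it
commutes with right multiplication by $GL_n(F)$.

Let $S$ be a closed polydisc in $\bbD^{mn^2}$, and let $s \in \Mat_n(B_e(S))$ be the
tautological matrix. The conditions defining $\tM$ and $\tM_{\le \lambda}$ can be tested
on geometric points. We show in two steps that they are Zariski closed.

First, $s$ is a section of $\cE_b$ where certain elements $h \in B_e(S)$ vanish, namely
the values at $s$ of the equations of $\cE_b$. A closed point $y$ of $\Spec B_e(C)$
defines an untilt of $S$, and the value $h(y)$ is a function on this untilt. At a
geometric point $x$ of $S$, the element $h$ lies in the principal ideal domain
$B_e(x)$, and the points $y$ give infinitely many distinct closed points of its
spectrum. So $h$ vanishes at $x$ if and only if all the $h(y)$ do. By \ref{zariski},
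the locus $S_1$ where $s$ is a section of $\cE_b$ is Zariski closed.

Second, consider $g_s \in G(\BdR(S_1))$. For a geometric point $x$ of $S_1$ let
$\Gr_{\lambda_x}$ be the cell containing $g_s(x)$. The class of $\lambda_x$ modulo the
coroot lattice is locally constant. Where it equals the class of $\lambda$, one has
$\lambda_x \le \lambda$ if and only if
$\langle \eta,\lambda_x \rangle \le \langle \eta,\lambda \rangle$ for all dominant
weights $\eta$. Let $r_\eta$ be the irreducible representation of $G$ with lowest weight
$-\eta$. The matrix $r_\eta(g_s(x))$ has a pole of order exactly
$\langle \eta,\lambda_x \rangle$. Our condition thus says that the entries of the
matrices $\xi^{\langle \eta,\lambda \rangle} r_\eta(g_s)$ have no pole at $x$.

Now an element of $\xi^{-j}\BdR^+$ lies in $\xi^{-j+1}\BdR^+$ exactly where its leading
coefficient vanishes, and this coefficient is a function on the untilt over $C^\sharp$.
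By induction on $j$ and \ref{zariski}, the locus where an element of $\BdR(S_1)$ has no
pole is Zariski closed. This proves the assertion for $\tM_{\le \lambda}$, and $\tM$ is
the union of finitely many of these. \hfill $\Box$

\subsection{The vanishing theorem}

\begin{thm}\label{artin}
Let $U$ be the intersection of $\tM$ with a closed polydisc in $\bbD^e$. Let $\cF$ be a
bounded complex of sheaves of $\Fl$-vector spaces on $\Gr_\Sigma$. Suppose that on each
cell $\Gr_\lambda$ its cohomology sheaves are constant and vanish in degrees
$> -d_\lambda$. Then $H^i(U,\cF) = 0$ for $i > 0$.
\end{thm}

{\it Proof.} The space $U$ is affinoid perfectoid by Prop. \ref{covering}. By
d\'evissage, and because cohomology on $U$ commutes with direct sums, we may assume that
$\cF$ is the extension by zero of $\Fl[d_\lambda]$ from one cell $\Gr_\lambda$.

Let $U'$ and $U''$ be the preimages in $U$ of $\Gr_{\le \lambda}$ and of
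$\Gr_{\le \lambda} - \Gr_\lambda$. Both are Zariski closed. Hence $U'$ is affinoid
perfectoid, $[U'']$ is a convex subset of $[U']$, and
$$H^i(U,\cF) = H^{i + d_\lambda}_!([U'] - [U'']) \,,$$
where the right hand side is formed on $U'$.

The morphism $U \ra \tM \ra M_\infty \ra \Gr_\Sigma$ is standard, by \ref{spaces} and
Lemma \ref{standard} (i). So is its base change $U' \ra \Gr_{\le \lambda}$. Every point
of $[U'] - [U'']$ has a rational neighbourhood $W \sub U'$ which does not meet $U''$.
Then $W \ra \Gr_\lambda$ is standard, and $W$ has index $\le d_\lambda$ by Prop.
\ref{cells}. The theorem follows from Prop. \ref{morse}. \hfill $\Box$

\begin{para}
{\it Proof of Theorem \ref{main} (i).} The space $\tM$ is a torsor over $M_K$ under
$\Gamma = E \rtimes K$. Choose a $K$-stable lattice $E_0 \sub E$. Then $\Gamma$ is the
union of the open pro-$p$ subgroups $\Gamma_n = \vpi^{-n}E_0 \rtimes K$.

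Let $U$ be as in Theorem \ref{artin}. It is a quasi-compact open subspace of $\tM$, and
is therefore stable under every sufficiently small open subgroup $H$ of $\Gamma_1$. The
quotient $U/H$ is quasi-compact, and it is separated and \'etale over $M_K$. We claim
that
\begin{equation}\label{quotient}
H^i_c(U/H,\cS_V) = 0 \quad \mbox{ for } i < 0 \,.
\end{equation}
Suppose first that the coefficients form a field of characteristic $\ell$. The Verdier
dual $\cF$ of $\cS_V$ is again an equivariant perverse sheaf \cite[VI.7, VI.8]{FS}. Its
cohomology sheaves are constant on each cell, since the stabilizers in $L^+G$ are
connected. So Theorem \ref{artin} applies to $\cF$. The dual of $H^i_c(U/H,\cS_V)$ is
$H^{-i}(U/H,\cF)$, and this group injects into $H^{-i}(U,\cF)$ because $H$ is pro-$p$.
This proves (\ref{quotient}) for such coefficients. It follows modulo $\ell^r$ by
d\'evissage, then over $\Zl$ by passing to the derived limit, and then over $\Qlb$.

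Now let $Y \sub M_K$ be quasi-compact and open. By Lemma \ref{standard} (ii), an open
and closed subspace $\widetilde Y$ of the preimage of $Y$ in $\tM$ is a
$\Gamma_n$-torsor over $Y$. It is quasi-compact, hence contained in some $U$. Choose $H$
as above, and let $Y' \sub M_K$ be the image of $U/H$. Then $\widetilde Y/H \ra Y$ is
finite \'etale of degree $[\Gamma_n:H]$. Pull-back, extension by zero and the trace give
maps
$$H^i_c(Y,\cS_V) \ra H^i_c(\widetilde Y/H,\cS_V) \ra H^i_c(U/H,\cS_V)
\ra H^i_c(Y',\cS_V) \,.$$
Their composition is $[\Gamma_n:H]$ times the natural map, and $[\Gamma_n:H]$ is a power
of $p$. By (\ref{quotient}) the natural map is zero for $i < 0$. Hence
$H^i_c(M_K) = 0$ for $i < 0$.

For $\Lambda = \Zl$, the $\ell$-torsion of $H^0_c(M_K)$ is a quotient of the group
$H^{-1}_c(M_K)$ formed with $V/\ell V$. We have just seen that this group is zero.
\hfill $\Box$
\end{para}

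\section{The supercuspidal part of the cohomology}

In this section $\Lambda$ is $\Qlb$ or $\Flb$, and $\vphi$ is a supercuspidal parameter.
By (F2), what we prove for $G$ holds also for $G_{b_0}$ if $b_0$ is basic.

\subsection{Injective envelopes}

\begin{para}
Let $Z_0$ be the group of elements $\lambda(\vpi)$, where $\lambda$ runs over the
cocharacters of the maximal split central torus of $G$. It is a discrete cocompact
subgroup of the centre of $G(F)$. For a character $\chi$ of $Z_0$ let $\Rep_\chi$ be the
category of representations of $G(F)$ on which $Z_0$ acts by $\chi$. The representations
$$\cP_{K,\chi} = \cInd_{KZ_0}^{G(F)} \chi$$
are projective in $\Rep_\chi$. Let $\cC_{\vphi,\chi} \sub \Rep_\chi$ consist of the
objects of finite length and of type $\vphi$. We call such an object {\it good} if it is
injective in $\Rep_\chi$.

We recall that finitely generated representations are noetherian. Over $\Qlb$ this is
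due to Bernstein, and over $\Flb$ it is proved in \cite{DHKM}. A representation is
cuspidal if its proper Jacquet modules vanish. Its matrix coefficients then have compact
support modulo the centre. If in addition it is finitely generated and $\Lambda[Z_0]$
acts through a finite-dimensional quotient, it is admissible. A finitely generated
admissible representation has finite length. For these facts see
\cite[II.2, II.5]{Vi}.
\end{para}

\begin{lemma}\label{essential}
Let $I$ be an essential extension of an irreducible representation $\pi$ with parameter
$\vphi$. Then every finitely generated subrepresentation $J$ of $I$ is cuspidal, of
finite length and of type $\vphi$.
\end{lemma}

{\it Proof.} Let $z$ be an element of the Bernstein centre which kills $\pi$. As $J$ is
noetherian, $z^nJ \cap \ker(z^n) = 0$ for large $n$. Hence $z^nJ \cap \pi = 0$, and so
$z^nJ = 0$. We apply this to the excursion operators and to the elements of $Z_0$, after
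subtracting the scalars by which they act on $\pi$. It follows that $J$ is of type
$\vphi$, and that $\Lambda[Z_0]$ acts on $J$ through a finite-dimensional quotient.

A non-zero proper Jacquet module of $J$ would be finitely generated, and would have an
irreducible quotient. Then $J$ would have a non-zero map to the parabolic induction of
this quotient, which contradicts (F3). So $J$ is cuspidal, hence admissible and of finite
length. \hfill $\Box$

\begin{lemma}\label{good}
Every object of $\cC_{\vphi,\chi}$ is a subobject of a good object, and also a quotient of
a good object. A good object is a direct summand of a finite sum of representations
$\cP_{K,\chi}$.
\end{lemma}

{\it Proof.} Let $\pi \in \cC_{\vphi,\chi}$ be irreducible, with injective envelope $I$ in
$\Rep_\chi$. Choose $K$ and a $K$-invariant linear form $l$ on $I$ which is non-zero on
$\pi$. By Lemma \ref{essential} the representation $I$ is cuspidal. So
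$v \mapsto (g \mapsto l(gv))$ maps $I$ to $\cP_{K,\chi}$. This map is injective on $\pi$,
hence on $I$, and it splits because $I$ is injective. Thus $I$ is finitely generated, and
it lies in $\cC_{\vphi,\chi}$ by Lemma \ref{essential}. The injective envelope of any
object of $\cC_{\vphi,\chi}$ is a finite sum of such representations $I$. This proves the
first and the last assertion.

By (F3) the contragredient of $\sigma \in \cC_{\vphi,\chi}$ has a supercuspidal type too.
Embed it in a good object $I$. Then $I$ is projective in $\Rep_{\chi^{-1}}$, so $I^\vee$ is
injective in $\Rep_\chi$. It is a good object with quotient $\sigma$. \hfill $\Box$

\subsection{Concentration in the middle degree}

Put $\Phi = i_b^* T_V i_{1!}$. For a representation $J$ of $G(F)$ let
$H^i_c \otimes_{G(F)} J$ be the coinvariants of the tensor product. A vector in $J^K$
defines a map $\cInd_K^{G(F)} \Lambda \ra J$. By (F2) we obtain in this way a natural map
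$$H^i_c \otimes_{G(F)} J \lra H^i(\Phi(J)) \,,$$
which is bijective for $J = \cInd_K^{G(F)} \Lambda$.

\begin{lemma}\label{height}
This map is bijective if $J$ is good. Both sides are then finitely generated over $G_b(F)$,
and vanish for $i < 0$.
\end{lemma}

{\it Proof.} We first show that $H^i_c(M_K)$ is free over $\Lambda[Z_0]$, using an analogue
of the decomposition of the Lubin-Tate tower by heights. Let $\eta$ be an $F$-rational
character of $G$, and fix a basis of the line bundle $\eta_*\cE_b$ over $B_e(C)$. A point
$s \in M_\infty(S)$ gives a unit $\eta(s)$ of $B_e(S)$. At every geometric point its divisor
is supported at $\infty$ and has degree zero. So $\eta(s)$ lies in $\underline F^\times(S)$.
Taking valuations, we get a locally constant function
$$M_K \lra \Hom(X^*(G)_F,{\mathbb Z}) \,.$$
It is $Z_0$-equivariant, and $Z_0$ acts freely on the target by translations. The
decomposition of $H^i_c(M_K)$ according to the fibres proves the freeness.

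By Lemma \ref{good} we may replace $J$ by $\cP_{K,\chi}$. Let $z_1,\ldots,z_r$ be a basis of
$Z_0$. The representation $\cP_{K,\chi}$ is obtained from $\cInd_K^{G(F)} \Lambda$ by
successively taking the cokernels of the injective maps $z_j - \chi(z_j)$. By freeness, the
induced maps on $H^i_c(M_K)$ and its successive quotients are injective as well. So both
sides are the same quotient of $H^i_c(M_K)$. This group is finitely generated by (F2), and
it is zero for $i < 0$ by Theorem \ref{main} (i). \hfill $\Box$

\begin{para}\label{proof ii}
{\it Proof of Theorem \ref{main} (ii).} We may assume that $b_0 = 1$ and that $\pi$ is
irreducible, say $\pi \in \cC_{\vphi,\chi}$. Put $B = T_V i_{1!} \pi$.

(a) {\it The support.} By (F3) the excursion operators act on $B$ by the same scalars as on
$\pi$. So the cohomology of $i_b^*B = \Phi(\pi)$ is of type $\vphi$. If $b$ is not basic, no
irreducible representation of $G_b(F)$ has parameter $\vphi$, and hence $i_b^*B = 0$. It
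follows that $B$ is the direct sum of the $i_{b!}i_b^*B$ for basic $b$. From now on let $b$
be basic.

(b) {\it Negative degrees.} If $\Lambda = \Qlb$, the cuspidal representation $\pi$ is itself
good, and $\Phi(\pi) \in D^{\ge 0}$ by Lemma \ref{height}. If $\Lambda = \Flb$, Lemma
\ref{good} gives for each $r$ an exact sequence
$$0 \lra \pi \lra J^0 \lra \cdots \lra J^{r-1} \lra \pi_r \lra 0$$
in $\cC_{\vphi,\chi}$ in which the $J^j$ are good. By Lemma \ref{height},
$H^i(\Phi(\pi)) \simeq H^{i-r}(\Phi(\pi_r))$ for $i < 0$. The right hand side vanishes for
large $r$ by (F1). So $\Phi(\pi) \in D^{\ge 0}$ in both cases. This holds for all $V$ and all
basic $b_0$. Since Hecke operators commute with colimits, it extends to every union of
representations of finite length and of type $\vphi$.

(c) {\it Positive degrees.} Suppose $H^j(i_b^*B) \neq 0$. Choose an irreducible subquotient,
and let $I$ be its injective envelope in the category of all representations of $G_b(F)$.
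There is a non-zero map $i_b^*B \ra I[-j]$. By (a) it gives a non-zero map
$B \ra i_{b!}I[-j]$, and by adjunction a non-zero map
$$\pi \lra i_1^* T_{V^\vee} i_{b!} I[-j] \,.$$
By Lemma \ref{essential}, step (b) applies to $I$. So the target lies in $D^{\ge j}$, and
therefore $j \le 0$.

(d) {\it Finite length.} We now know that $\Phi$ is an exact functor from $\cC_{\vphi,\chi}$ to
representations of $G_b(F)$. So $\Phi(\pi)$ is a quotient of $\Phi(J)$ for a good $J$, and it
is finitely generated by Lemma \ref{height}. It is admissible by (F1), hence of finite
length. \hfill $\Box$
\end{para}

\begin{para}
{\it Proof of Theorem \ref{main} (iii).} Let $\sigma \in \cC_{\vphi,\chi}$. As $\sigma$ is
admissible, $\Hom_{G(F)}(H^i_c,\sigma)$ is the linear dual of
$H^i_c \otimes_{G(F)} \sigma^\vee$. Choose a presentation
$J_1 \ra J_0 \ra \sigma^\vee \ra 0$ by good objects. By Lemma \ref{height} and part (ii), the
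space $H^i_c \otimes_{G(F)} \sigma^\vee$ is zero if $i \neq 0$ or if $b$ is not basic, and it is
$\Phi(\sigma^\vee)$ otherwise. Taking $\sigma = \pi$ gives the assertions about
$\Hom_{G(F)}(H^i_c,\pi)$, the type being determined by (F3).

Finally, suppose that $\pi$ is a subquotient of a quotient of $H^i_c$ which lies in
$\Rep_\chi$. Then $H^i_c$ has a non-zero map to a good object $\sigma$ containing $\pi$. So
$i = 0$ and $b$ is basic. \hfill $\Box$
\end{para}

\subsection{Consequences for the Kottwitz conjecture}

\begin{para}\label{HKW}
Let $\Lambda = \Qlb$. Let $V$ be the irreducible representation $r_\mu$ attached to $\mu$, and
let $b$ be the basic element of $B(G,\mu)$. For an irreducible representation $\rho$ of
$G_b(F)$ put
$$R\Gamma(G,b,\mu)[\rho] = \varinjlim_K R\Hom_{G_b(F)}(R\Gamma_c(M_K,\cS_V),\rho) \,.$$
We recall \cite[Thm. 1.0.2]{HKW}. Suppose that $F$ is $p$-adic, and assume the refined local
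Langlands correspondence \cite[Conj. G]{Ka}. Let $\rho$ lie in the packet $\Pi_\phi(G_b)$ of a
discrete parameter $\phi$ with centralizer $S_\phi$. Suppose that $\Pi_\phi(G)$ consists of
supercuspidal representations and that the Fargues-Scholze parameter of $\rho$ is
supercuspidal. Then the Euler-Poincar\'e characteristic of this complex is
$$\sum_{\pi \in \Pi_\phi(G)} \dim \Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu) \cdot \pi \,.$$
Here $\delta_{\pi,\rho}$ is the representation of $S_\phi$ defined in \cite[\S 2]{HKW}. For
quasi-split $G$ it is $\tau_\pi^\vee \otimes \tau_\rho$, where $\tau_\pi$ and $\tau_\rho$ are the
labels of $\pi$ and $\rho$ in their packets.
\end{para}

\begin{cor}\label{kottwitz}
If the Fargues-Scholze parameter of $\rho$ is supercuspidal, then $R\Gamma(G,b,\mu)[\rho]$ is
concentrated in degree zero, and is a finite direct sum of irreducible supercuspidal
representations. Under the assumptions of \ref{HKW} there is an isomorphism of representations
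of $G(F)$
$$R\Gamma(G,b,\mu)[\rho] \simeq \bigoplus_{\pi \in \Pi_\phi(G)}
\pi^{\oplus \dim \Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu)} \,.$$
\end{cor}

{\it Proof.} By (F2) and adjunction the complex is $i_1^* T_{V^\vee} i_{b*}\rho$. The argument of
\ref{proof ii} (a) shows that $i_{b*}\rho$ vanishes on the non-basic strata, and it vanishes on
the other basic strata because these are open. So $i_{b*}\rho = i_{b!}\rho$, and Theorem
\ref{main} (ii) applies. The centre of $G(F)$ acts on the tower through the centre of $G_b(F)$,
so the resulting representation has a central character. Being cuspidal, it is semisimple. The
last assertion now follows from \ref{HKW}. \hfill $\Box$

\medskip

For the Lubin-Tate tower the multiplicity is $n$, as in \cite{St}.

\begin{para}
Now let $F$ be $p$-adic, and let $G$ be quasi-split and semisimple. The centralizer $S_\vphi$ of
the supercuspidal parameter $\vphi$ is finite. By \cite[X.2]{FS}, see also \cite{HJ}, the spectral
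action gives a monoidal action $\tau \mapsto \Act_\tau$ of $\Rep(S_\vphi)$ on the compact objects
of $D(\Bun_G)$ with parameter $\vphi$. One has $T_V = \Act_{V|S_\vphi}$. If $V$ is a
representation of ${}^LG$, then
\begin{equation}\label{act}
T_V \simeq \bigoplus_{\tau \in {\rm Irr}(S_\vphi)}
\Act_\tau \boxtimes \Hom_{S_\vphi}(\tau,V \circ \vphi) \,,
\end{equation}
compatibly with the action of $W_F$. We regard a representation of $G_b(F)$, $b$ basic, as an
object of $D(\Bun_G)$ by means of $i_{b!}$.
\end{para}

\begin{cor}\label{weil}
Assume the refined local Langlands correspondence. Suppose that the packets $\Pi_\vphi(G_b)$, for
basic $b$, consist of supercuspidal representations, and that the member
$\pi_0 \in \Pi_\vphi(G)$ with trivial label has Fargues-Scholze parameter $\vphi$. Then
$\tau \mapsto \pi_\tau := \Act_\tau(\pi_0)$ is a bijection from ${\rm Irr}(S_\vphi)$ to the
disjoint union of these packets. For every representation $V$ of ${}^LG$ there is a
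$W_F$-equivariant isomorphism
$$T_V(\pi_\tau) \simeq \bigoplus_{\tau' \in {\rm Irr}(S_\vphi)}
\pi_{\tau'} \boxtimes \Hom_{S_\vphi}(\tau', \tau \otimes (V \circ \vphi)) \,.$$
\end{cor}

{\it Proof.} Every irreducible $\tau$ occurs in some representation $V$ of $\hat G$. So
$\pi_\tau$ is a direct summand of $T_V(\pi_0)$, and by Theorem \ref{main} (ii) it is a sum of
supercuspidal representations in degree zero. Let $m_\tau \ge 0$ be the multiplicity of $\pi_0$ in
$\pi_\tau$. By Cor. \ref{kottwitz}, the multiplicity of $\pi_0$ in $T_V(\pi_0)$ is
$\dim V^{S_\vphi}$. Hence
$$\sum_\tau m_\tau \dim \Hom_{S_\vphi}(\tau,V) = \dim V^{S_\vphi}$$
for all $V$. The trivial representation has $m_\tau = 1$ and already accounts for the right hand
side. As no term is negative, $m_\tau = 0$ for all other $\tau$.

The functor $\Act_{\tau^\vee}$ is adjoint to $\Act_\tau$. So $\Hom(\pi_\tau,\pi_{\tau'})$ has the
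same dimension as $\Hom_{S_\vphi}(\tau,\tau')$, and the $\pi_\tau$ are irreducible and pairwise
distinct. They are the constituents of the objects $T_V(\pi_0)$. By Cor. \ref{kottwitz}, with the
roles of $G$ and $G_b$ exchanged, these constituents are exactly the members of the packets. The
formula follows from (\ref{act}). \hfill $\Box$

\medskip

{\it Remark.} This is the formula conjectured by Kottwitz, with the packets labelled by the
spectral action. A result of this kind for odd unitary groups was obtained with global input in
\cite{BMHN}. We do not show that $\tau$ is the endoscopic label of $\pi_\tau$.

\section{Appendix}

\subsection{Weierstrass domains in smooth affinoids}

The following proposition is a relative form of Artin vanishing. The use of Huber's comparison
theorem together with Gabber's affine Lefschetz theorem follows Hansen's proof of the absolute
form \cite{Ha2}. The coefficients are again $\Fl$. Note that every finite extension of $k((t))$ is
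a field of the same form.

\begin{prop}\label{runge}
Let $P$ be a smooth affinoid of dimension $d$ over $k((t))$, let $f \in \cO(P)$, and put
$P' = \{|f| \le 1\}$. Then $H^i(P_C,P'_C) = 0$ for $i > d$.
\end{prop}

{\it Proof.} We first show that, over the field $k((t))$ itself,
\begin{equation}\label{arithmetic}
H^i(P,P') = 0 \quad \mbox{ for } i > d+1 \,.
\end{equation}
By the Mayer-Vietoris sequence we may replace $P$ by $\{|f| \ge 1\}$. Then $u = 1/f$ is a power
bounded unit, and $P' = \{|u| = 1\}$. Choose a $k[[t]]$-algebra $A \sub \cO(P)$, topologically of
finite type, which contains $u$ and satisfies $A[1/t] = \cO(P)$. As $u$ is invertible in $A[1/t]$,
we have affine open immersions
$$\Spec A[1/t] \stackrel{j}{\lra} \Spec A[1/u] \stackrel{h}{\lra} \Spec A \,.$$
The ring $A$ has dimension at most $d+1$. It is a quotient of a ring $k[x_1,\ldots,x_n][[t]]$, so
it is excellent \cite{Va}, and $x \mapsto \dim \overline{\{x\}}$ is a dimension function on its
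spectrum. We use three theorems.

(1) For an open subset $O \sub \Spec A/t$, the cohomology of its preimage in $P$ under
specialization is the cohomology of $O$ with coefficients in the restriction of $R(hj)_*\Fl$
\cite[Thm. 3.5.13]{Hu}.

(2) The cohomology of a torsion sheaf on $\Spec A$ is equal to that of its restriction to
$\Spec A/t$ \cite{Ga}.

(3) If $\cF$ is a constructible sheaf on $\Spec A[1/u]$, then the stalks of $R^qh_*\cF$ vanish at
all points of dimension $> d+1-q$. This is the affine Lefschetz theorem
\cite[Exp. XV, Thm. 1.1.2]{ILO}.

By (1) and (2), the cohomology of $P$ is that of $Rj_*\Fl$ on $\Spec A[1/u]$. By (1), the
cohomology of $P'$ is that of the restriction of $Rj_*\Fl$ to the closed complement of $j$. Hence
$$H^i(P,P') = H^i(\Spec A[1/u], j_!\Fl) \,.$$
By (2), the Leray spectral sequence for $h$ has the terms $H^r(\Spec A/t, R^qh_*j_!\Fl)$. The scheme
$\Spec A/t$ is affine and of finite type over $k$. By (3) and Artin's vanishing theorem for such
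schemes, these terms are zero for $r > d+1-q$. This proves (\ref{arithmetic}).

The groups $H^i(P_C,P'_C)$ are finite \cite[Prop. 6.1.1]{Hu}, and almost all of them are zero. After
a finite extension of $k((t))$ we may assume that the Galois group acts trivially on them. This group
has $\ell$-cohomological dimension one, and its first cohomology with coefficients in $\Fl$ is
non-zero. So if $H^i(P_C,P'_C) \neq 0$, the Hochschild-Serre spectral sequence shows that
$H^{i+1}(P,P') \neq 0$. By (\ref{arithmetic}) this forces $i \le d$. \hfill $\Box$

\end{document}
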